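# Vanishing cycles and monodromy of Donaldson pencils on symplectic four-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the vanishing cycles, and hence generators for the monodromy group, of every Donaldson pencil of large degree on a closed symplectic 4-manifold X. If X is simply connected, the monodromy group is an r-spin mapping class group. This answers a question of Banerjee and Salter, and Baykur's question on pencils with full monodromy. If X is not simply connected, the result is new even for projective surfaces.

## 1. Introduction

Donaldson [D3] asked which simple closed curves on a smooth member of a linear system are vanishing cycles. The best previous results are the following.

- Salter [S], building on Crétois–Lang [CL], treated toric surfaces. Banerjee and Salter treated complete intersections [BS1], and then sufficiently ample systems on all **simply connected projective** surfaces [BS2]. There the monodromy group is an r-spin mapping class group.
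- For other projective surfaces, Banerjee showed that the monodromy group can have infinite index. He determined it up to finite index modulo terms of the Johnson filtration [B1], and proved density results for its action on character varieties [B2]. These results do not identify the vanishing cycles.
- For symplectic manifolds, the vanishing cycles of a Donaldson pencil are conjugate under symplectomorphisms of the fibre [AMP]. Examples of pencils with full monodromy appear in [BSu].

Banerjee and Salter [BS2, §1] ask whether their theorem extends to simply connected symplectic 4-manifolds. They also record Baykur's question of which symplectic 4-manifolds have a pencil with full monodromy.

### Setting

Let $(X,\omega)$ be a closed connected symplectic 4-manifold with canonical class $K$, and let $L$ be a Hermitian line bundle of curvature $-i\omega$. Fix any line bundle $E$, possibly trivial, and put $L_k=L^k\otimes E$. For large $k$, Donaldson's construction (see §3) gives a Lefschetz pencil $[s_0:s_1]$ of sections of $L_k$.

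Let $\Sigma=\{s_0=0\}$, and let $\Gamma\le \mathrm{Mod}(\Sigma)$ be the monodromy group. We allow vanishing cycles along arbitrary paths of regular values. They form a $\Gamma$-invariant set, and their Dehn twists $\tau_c$ generate $\Gamma$. The surface $\Sigma$ is connected, its genus tends to infinity with $k$, and $\pi_1\Sigma\to\pi_1X$ is onto.

Let $Q\to X$ be the circle bundle of $\det_{\mathbb C}TX\otimes L_k^{-1}$. Adjunction identifies the restriction of this line bundle with $T\Sigma$. This gives a bundle map from the unit tangent bundle,
$$j:U\Sigma\to Q.$$
A simple closed curve is **admissible** if it is nonseparating and $j$ sends its tangent lift to a null-homotopic loop.

A **block** is a compact connected subsurface $S\subset\Sigma$ with nonempty boundary and genus at least 7, such that $\pi_1S\to\pi_1X$ is trivial. Isotopy and inclusion generate an equivalence relation on blocks. Fix a compatible metric $h$ on $X$, and $\varepsilon>0$ less than a third of its injectivity radius. A block is **small** if it lies in an open $\varepsilon$-ball of $X$. It is **accessible** if it is equivalent to a small block. These notions refer only to $\Sigma\subset X$, and not to the pencil.

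### Results

Theorems 1–3 hold for all sufficiently large $k$.

**Theorem 1.** A simple closed curve on $\Sigma$ is a vanishing cycle if and only if it is admissible and is a nonseparating curve of some accessible block. The vanishing cycles form one $\Gamma$-orbit.

**Theorem 2.** Suppose $\pi_1X$ is virtually polycyclic, for example finite or abelian. Then $c$ is a vanishing cycle if and only if $c$ is admissible and $\pi_1(\Sigma\setminus c)\to\pi_1X$ is onto.

If $X$ is simply connected, then $\pi_1Q=\mathbb Z/r$, where $r$ is the divisibility of $K+c_1(L_k)$. In that case $\phi=j_*:H_1(U\Sigma)\to\mathbb Z/r$ is an $r$-spin structure.

**Theorem 3.** If $X$ is simply connected, then $\Gamma$ is the full stabilizer $\mathrm{Mod}(\Sigma)[\phi]$.

**Corollary 4.** A closed symplectic 4-manifold $X$ has a Lefschetz pencil whose monodromy group is the whole mapping class group of the closed fibre if and only if $X$ is simply connected and either $b_2(X)\ge2$ or $X$ is diffeomorphic to $\mathbb{CP}^2$.

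If $X$ is projective and $L,E$ are holomorphic, Donaldson's sections can be taken holomorphic [D1, D2]. By Zariski's theorem, a generic such pencil has the same monodromy group and vanishing cycles as the linear system $|L_k|$. So Theorem 1 answers Donaldson's question in large degree for every projective surface. Theorem 2 covers, among others, all abelian, Enriques and bielliptic surfaces.

Our bound on $k$ is not effective, unlike that of [BS2]. We do not know whether Theorem 2 holds for every fundamental group.

### Method

We follow the strategy that Ferretti [F] used to pass from singularities to positive braids. One finds a configuration of twists of type $E$, attaches further curves one band at a time, and applies the Calderon–Salter generation theorem. For a braid, the brick diagram supplies the further curves. A Donaldson pencil comes with no such picture. The main new step, Proposition 11, obtains the curves from local information alone.

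We also use the limits of rescaled sections studied by Mohsen [M], the idea of implanting a singularity from [B1, BS2], and disc-pushing subgroups, as in [S].

## 2. Framed surfaces

Let $S$ be a compact connected oriented surface with nonempty boundary and a framing $\psi$. Write $\psi(c)$ for the winding number of an oriented curve. Let $\mathrm{Mod}(S)[\psi]$ be the group of mapping classes that fix $\partial S$ pointwise and preserve $\psi$ up to homotopy rel $\partial S$. Two curves are *dual* if they meet once, transversally. We use three known results.

**(F1)** [PS] The geometric monodromy group of an isolated plane curve singularity of genus at least 5, not of type $A_n$ or $D_n$, is $\mathrm{Mod}(M)[\psi]$. Here $M$ is the Milnor fibre and $\psi$ is given by the Hamiltonian vector field.

**(F2)** [CS2, Theorem B(II)] Let $Y$ be a regular neighbourhood of ten curves whose intersection graph is the tree $E_{10}$. It has genus 5 and one boundary component. Let $S$ be obtained from $Y$ by attaching disjoint bands. For each band, choose a nonseparating simple closed curve made of its core and an arc in $Y$. If these curves and the original ten have $\psi$-winding number zero, then their twists generate $\mathrm{Mod}(S)[\psi]$.

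**(F3)** [RW, Theorem 2.9] In genus at least 2, the framings with the boundary values of $\psi$ form exactly two $\mathrm{Mod}(S)$-orbits. They are distinguished by a generalized Arf invariant, which can be changed by altering the framing inside any given one-holed torus.

A *lasso* at $y\in\partial S$ is a nonseparating simple closed curve joined to $y$ by an embedded arc. We orient the curve so that the arc arrives on its left.

**Lemma 5.** Let $(S,\psi)$ have genus at least 3.

(a) Every integer is the winding number of an oriented nonseparating curve, and $\mathrm{Mod}(S)[\psi]$ is transitive on those with a given winding number. The same holds for lassos at $y$.

(b) Every nonseparating curve has a dual curve of any prescribed winding number.

(c) Let $W\subset S$ be a connected subsurface of genus at least 3 containing $y\in\partial S$. A $\mathrm{Mod}(S)[\psi]$-invariant subgroup of $\pi_1(S,y)$ that contains the image of $\pi_1(W,y)$ is the whole group.

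*Proof.* This is the framed change-of-coordinates principle (compare [CS2, §2]). Let $Y$ be a connected subsurface that is interior or meets $\partial S$ in one interval. Assume that its complement is connected of genus at least 2. We claim:

(i) Every framing of $Y$ is homotopic to $\theta^*\psi|_Y$ for some $\theta\in\mathrm{Diff}(S,\partial S)$.

(ii) If $\theta^*\psi|_Y\simeq\psi|_Y$, then $\theta$ agrees on $Y$ with an element of $\mathrm{Mod}(S)[\psi]$.

For (i), extend the framing over $S$ with the boundary values of $\psi$. The only obstruction is an Euler number, which vanishes by Poincaré–Hopf. Correct the Arf invariant outside $Y$ and apply (F3).

For (ii), homotope $\theta^*\psi$ to equal $\psi$ on $Y$. By (F3), gluing in $Y$ maps the two orbits of framings of the complement onto the two orbits for $S$, hence bijectively. So a diffeomorphism supported in the complement carries $\theta^*\psi$ to $\psi$.

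Parts (a) and (b) follow from (i), (ii) and the ordinary change-of-coordinates principle. In (c), the subgroup contains lassos of all winding numbers, by (a) for $W$. It therefore contains all lassos, by (a) for $S$. Lassos generate $\pi_1(S,y)$. ∎

## 3. Local structure of Donaldson pencils

Norms and balls $B_R(x)$ now refer to the rescaled metric $kh$. A sequence of pairs $s=(s_0,s_1)$ of sections of $L_k$ is *asymptotically holomorphic* if $|\nabla^ps|\le C_p$ and $|\nabla^p\bar\partial s|\le C_pk^{-1/2}$ for all $p$. A section is *$\eta$-transverse* if, wherever its norm is below $\eta$, its derivative has a right inverse of norm at most $\eta^{-1}$.

A *Donaldson sequence* is an asymptotically holomorphic sequence for which $s_0$, $(s_0,s_1)$ and $\partial(s_1/s_0)$ are $\eta$-transverse, for a fixed $\eta>0$. We fix one. The following facts are due to Donaldson [D2]. See also [A, Lemmas 2.2–2.3 and Theorem 3.2], which covers the bundles $L_k$, and [AMP, Proposition 2.8].

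**(D1)** For large $k$, a Donaldson sequence defines a Lefschetz pencil with symplectic fibres, after a modification that tends to zero in $C^1$. The critical points correspond to the zeros of $\partial(s_1/s_0)$. A continuous family of Donaldson sequences with uniform constants gives an isotopy of pencils.

**(D2)** A continuous path of uniformly asymptotically holomorphic sequences that starts at a Donaldson sequence can be approximated by such a family with the same starting point. The approximation is in $C^2$, within any fixed $\delta>0$.

**(D3)** Around any points $x_k$ there are Darboux coordinates and trivializations of $L_k$ in which a subsequence of $s$ converges, smoothly on compact sets, to $(f_0,f_1)e^{-|z|^2/4}$, with $f_0,f_1$ entire on $\mathbb C^2$. Every pair of polynomials $(P_0,P_1)$ is the limit of some asymptotically holomorphic sequence.

Apply (D2) to the straight line between our sequence and one with limit $(P_0,P_1)$. For large $k$ in the subsequence, we get an isotopy of pencils starting at the given one. On any fixed ball, its sections at time $t$ are as close as we wish to
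$$\big((1-t)f_i+tP_i\big)e^{-|z|^2/4}.$$
We call this **planting** $(P_0,P_1)$ at $x_k$. An isotopy of pencils identifies their vanishing cycles and monodromy groups.

**Lemma 6.** For every $\rho$ there is $R$ such that, for all large $k$ and all $x\in X$, some compact connected subsurface of $\Sigma\cap B_R(x)$ of genus at least 7 contains $\Sigma\cap B_\rho(x)$ in its interior. This holds uniformly in families as in (D1).

*Proof.* Otherwise there are $k_n\to\infty$ and points $x_n$ (and parameters $t_n$) for which $R=n$ fails. Pass to a limit $f=f_0$. Transversality gives, for some $\eta'>0$,
$$|df|+(1+|z|)|f|\ \ge\ \eta' e^{|z|^2/4}.\tag{1}$$
So $Z=f^{-1}(0)$ is smooth, and the surfaces converge to it in $C^1$ on compact sets. It suffices to show that $Z$ is nonempty, connected and of infinite genus.

By (1), $|df|\to\infty$ at infinity on each set $\{|f|\le m\}$. Hence the components of the critical set are compact analytic sets, and so are points. Also $|f|$ satisfies the Palais–Smale condition off $Z$, and $\{|f|\le\delta\}$ is a product of $Z$ with a disc for small $\delta$.

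Morsify $f$ in small neighbourhoods of its critical points. Since $\log|f|$ is pluriharmonic near the new critical points, they all have index 2. So $\mathbb C^2$ is obtained from $Z$, up to homotopy, by attaching 2-cells. Thus $Z$ is nonempty and connected.

Let $\Omega=dz_1\wedge dz_2/df$ be the residue form on $Z$. By (1), $|\Omega|\le Ce^{-|z|^2/4}$. Since $|f|\le Ce^{|z|^2/4}$, Jensen's formula shows that the area of $Z_R=Z\cap\{|z|\le R\}$ grows polynomially. So the forms $\alpha=p\,\Omega$, with $p$ a polynomial, form an infinite-dimensional space of holomorphic forms with $|\alpha|\in L^1\cap L^2$. By the coarea formula, for each $\alpha$ there are regular radii $R_n\to\infty$ with
$$\ell_n=\int_{\partial Z_{R_n}}|\alpha|\to0 .$$

A separating curve in $Z$ is homologous to a union of components of $\partial Z_{R_n}$, for all large $n$. So $\alpha$ has period zero on it. If $Z$ had finite genus, then $H_1(Z)$ modulo separating curves would have finite rank. Some nonzero $\alpha$ would then be exact, say $\alpha=du$.

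On each boundary circle, $\bar\alpha$ has integral zero and $u$ varies by at most $\ell_n$. Stokes' theorem gives
$$\Big|\int_{Z_{R_n}}\alpha\wedge\bar\alpha\Big|=\Big|\int_{\partial Z_{R_n}}u\,\bar\alpha\Big|\le\ell_n^2\to0 .$$
This forces $\alpha=0$, a contradiction. ∎

Over a ball in $X$, the bundle $Q$ has a section, unique up to homotopy. Its pullback by $j$ is the **local framing** of the part of $\Sigma$ in that ball. For a subsurface $T$, we write $\mathrm{Mod}(T)[\psi]\subset\Gamma$ when the image of this group lies in $\Gamma$.

**Lemma 7.** Fix $R$. For all large $k$, every compact connected subsurface $T\subset\Sigma\cap B_R(x)$, with its local framing $\psi$, satisfies $\mathrm{Mod}(T)[\psi]\subset\Gamma$.

*Proof.* Take a sequence of counterexamples with $k\to\infty$, and a limit $(f_0,f_1)$ at their centres. Choose a ball $B\subset\mathbb C^2$ of radius greater than $R$ whose boundary is transverse to $f_0^{-1}(0)$.

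Choose a generic polynomial $P$ of degree $d\ge7$ close to $f_0$ near $\bar B$. We take it so close that the zero sets of $(1-t)f_0+tP$ in $\bar B$ are all smooth and transverse to $\partial B$.

For small $\lambda$, the polynomial $\lambda^dP(z/\lambda)$ is a Morsification of the leading form of $P$, which is an ordinary $d$-fold point. So for a large ball $B'\supset B$, the surface $M=P^{-1}(0)\cap B'$ is the Milnor fibre of that singularity. By (F1), the twists about the vanishing cycles of $P$ generate $\mathrm{Mod}(M)[\psi]$. The Hamiltonian framing is the local framing, because adjunction sends the Hamiltonian field to a constant section.

Plant $(P,1)$. On $B'$ the final pencil is $C^1$-close to $P$, with one critical point near each critical point of $P$. So its monodromy group contains $\mathrm{Mod}(M)[\psi]$. The isotopy carries $T$ into $M$ within $B$, so it respects the local framing. Hence $\mathrm{Mod}(T)[\psi]\subset\Gamma$, a contradiction. ∎

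## 4. The condition in Theorem 1 is necessary

Disjoint blocks are equivalent, since joining them by a band gives a block. Two small blocks that meet lie in a $3\varepsilon$-ball for $h$, so a neighbourhood of their union is a block. Thus **all small blocks are equivalent**.

**Lemma 8.** Transport along a continuous family $F_t$ of transversally cut out symplectic zero sets of sections of $L_k$ preserves blocks and admissible curves. If every $F_t$ contains a small block, it also preserves accessibility. For $\theta\in\Gamma$ we have $j\circ d\theta\simeq j$.

*Proof.* The maps $UF_t\to Q$ vary continuously. This gives the first assertion. It also gives the last, since a loop in $\mathbb{CP}^1$ lifts to a loop in $\mathbb C^2\setminus0$. A small block stays small for nearby $t$, and all small blocks are equivalent. So accessibility is locally constant in $t$. ∎

**Proposition 9.** For large $k$, every vanishing cycle is admissible and is nonseparating in an accessible block.

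*Proof.* Take a sequence of counterexamples $c_k$, belonging to critical points $x_k$, and a limit $(f_0,f_1)$ at $x_k$. By uniform transversality, $f_0(0)\neq0$ and the origin is a nondegenerate critical point of $f_1/f_0$.

Choose generic polynomials $P_0,P_1$ of the same degree $d\ge7$, close to $f_0,f_1$ near the origin. We take them so close that this critical point persists along the straight line, ending at a point $p$.

By genericity, every member of the plane pencil $[P_0:P_1]$ is irreducible with at most one node. So the affine smooth part of every member contains a compact connected subsurface of genus at least 7. By compactness of $\mathbb{CP}^1$, these subsurfaces can be taken in one ball $B'$, and they survive any sufficiently $C^1$-small perturbation of $(P_0,P_1)$ on $B'$.

The member through $p$ is irreducible, so its subsurface can be chosen to join the two boundary circles of a small neighbourhood of the node. In nearby fibres, the vanishing cycle of $p$ is therefore nonseparating in a subsurface of genus at least 7 inside $B'$. Its local winding number is zero, as one sees in the model $z_1z_2=\lambda$.

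Plant $(P_0,P_1)$. Every regular fibre of the final pencil contains a small block. The vanishing cycle of the critical point near $p$ has the asserted properties in nearby fibres. By Lemma 8, it keeps them along every path of regular values. By Lemmas 6 and 8, it also keeps them when the reference fibre is carried back along the isotopy. The curve $c_k$ arises in this way, a contradiction. ∎

## 5. From local to global

All radii in this section are independent of $k$, and $k$ is large enough for Lemmas 6 and 7 to apply to them.

### The cut surface

Let $R_0$ be given by Lemma 6 for $\rho=1$. Every point of $X$ is within $R_0$ of $\Sigma$. Cover $\Sigma$ by the interiors of finitely many connected subsurfaces of genus at least 7, each lying in an $R_0$-ball.

Fix one of them, $W_*\subset B_{R_0}(x_*)$. By Lemma 5, choose dual curves
$$a,b\subset W_*\quad\text{with local winding numbers }1\text{ and }0 .$$
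Then $b$ is admissible, and $\tau_b\in\Gamma$ by Lemma 7.

Add $W_*$ to every member of the cover that meets $a$. Then enlarge the members slightly so that their boundaries are in general position. Call the results *pieces*.

Cut $\Sigma$ along $a$. The two new boundary circles have winding numbers $1$ and $-1$ in the boundary orientation. So the local framing extends over a disc $D$ glued to one of them. Let $\Sigma'$ be the resulting surface, which has one boundary circle.

Map $D$ into $B_{R_0}(x_*)$, extending the map on its boundary. The extended framing gives a bundle map $j:U\Sigma'\to Q$. Each piece becomes a connected subsurface of $\Sigma'$ of genus at least 6. It either contains a neighbourhood of $D\cup\partial\Sigma'$ or is disjoint from this set.

Say that a subset of $\Sigma'$ has *size* $\rho$ if its image lies in a $\rho$-ball. Pieces have size $3R_0$. We will use the following property.

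**(†)** For each $\rho$ there is $\rho^+$ such that every subset of size $\rho$ lies in the interior of a connected union of pieces of size $\rho^+$.

To see this for a subset mapping into $B_\rho(x)$, apply Lemma 6 to $B_{\rho+2R_0}(x)$. Take all pieces that meet the resulting connected surface. Their union stays connected after cutting, because $a$ is nonseparating in $W_*$.

Put $\rho_1=(R_0+1)^+$ and $\rho_2=2\rho_1+3R_0+1$. Let $T_1,\dots,T_n$ be the connected unions of pieces of size $\rho_2^+$. Each has a local framing $\psi$. Call a loop in $UT_i$ *horizontal* if it has degree zero with respect to $\psi$. Projection identifies the group of horizontal loops at a given vector with $\pi_1T_i$.

Fix a unit vector $v_0$ at the centre of $D$.

**Lemma 10.** The kernel of $j_*:\pi_1(U\Sigma',v_0)\to\pi_1Q$ is normally generated by the horizontal loops in the $UT_i$.

*Proof.* These loops lie in the kernel. Conversely, let $H$ be a map of a disc to $Q$ with boundary $j\gamma$. Triangulate the disc so that each triangle has image of diameter less than 1 in $X$. We extend $\gamma$ to a map from the 1-skeleton to $U\Sigma'$.

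For an interior vertex $u$, choose $v_u\in U\Sigma'$ and a path from $H(u)$ to $j(v_u)$ over the $R_0$-ball centred at the image of $u$. At boundary vertices use constant paths.

For an interior edge $uu'$, use (†) to join $v_u$ to $v_{u'}$ over a set of size $\rho_1$. Over a ball, $\pi_1Q$ is generated by the fibre. So after adding fibre rotations, the image of this path is homotopic over a ball to $H(uu')$, extended by the chosen paths at its ends.

The boundary of each triangle is now a loop over a set of size $\rho_2$, and its image in $Q$ is null-homotopic over a ball. It is therefore a horizontal loop in some $UT_i$. Finally, $\gamma$ is a product of conjugates of these loops. ∎

### Pushing the disc

For $\gamma\in\pi_1(U\Sigma',v_0)$, choose an isotopy $\theta_t$ of $\Sigma'$ rel boundary with
$$\theta_0=\mathrm{id},\qquad \theta_1|_D=\mathrm{id},\qquad d\theta_t(v_0)=\gamma(t).$$
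Removing $D$ and regluing, $\theta_1$ defines $\mathrm{Push}(\gamma)\in\mathrm{Mod}(\Sigma)$. This is the usual disc-pushing map, and
$$N=\{\gamma:\mathrm{Push}(\gamma)\in\Gamma\}$$
is a subgroup of $\pi_1(U\Sigma',v_0)$. We do not know in advance that $N$ is normal, and this is the difficulty in the next proof.

**Proposition 11.** $\ker j_*\subset N$.

*Proof.* Call a diffeomorphism of $\Sigma'$ *local in $T_i$* if it is supported in $T_i$, is the identity near $\partial T_i\cup D$, and preserves $\psi$ up to homotopy rel $\partial T_i\cup D$. By Lemma 7 it induces an element of $\Gamma$. We note three facts.

1. *Local diffeomorphisms preserve $N$.* Indeed, $\theta\,\mathrm{Push}(\gamma)\,\theta^{-1}=\mathrm{Push}(d\theta\circ\gamma)$.

2. *Every class in $\mathrm{Mod}(T_i)[\psi]$ has a local representative.* This is clear if $T_i$ misses $D$. Otherwise choose a representative that fixes $D$. The homotopy of framings rotates some integer number of times over $D$, and a power of the twist about $\partial D$ removes this rotation.

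3. *If $D\subset T_i$, the horizontal loops in $UT_i$ at $v_0$ lie in $N$.* Take $\theta_t$ supported in $T_i$. Up to sign, the homotopy $\theta_t^*\psi$ rotates over $D$ by the degree of the loop, which is zero. So $\theta_1$ is local.

Now let $\gamma$ be any path in $U\Sigma'$ starting at $v_0$, whose projection is in general position with respect to the boundaries of the pieces. Put $\gamma_t=\gamma|_{[0,t]}$ and
$$N_t=\gamma_t^{-1}N\gamma_t\le\pi_1(U\Sigma',\gamma(t)).$$

**Claim.** If $\gamma(t)\in UT_i$, then all horizontal loops in $UT_i$ at $\gamma(t)$ lie in $N_t$.

Call a maximal time interval spent in $UT_i$ a *visit* to $T_i$. There are finitely many visits. If the claim holds for $i$ at one time of a visit, it holds throughout that visit. By fact 3 it holds for visits that start at time 0. We induct on the starting time, over all $i$ at once.

Suppose a visit to $T_i$ starts at time $t>0$, at the point $y\in\partial T_i$. Let $A\le\pi_1(T_i,y)$ consist of the loops whose horizontal lifts at $\gamma(t)$ lie in $N_t$. We check the hypotheses of Lemma 5(c).

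Choose a piece $W\subset T_i$ containing $y$. By (†), $W$ lies in the interior of some $T_l$. The current visit to $T_l$ began before time $t$. By induction, $A$ contains the image of $\pi_1(W,y)$.

Next let $\theta$ be local in $T_i$. The path $d\theta\circ\gamma_t$ is obtained from $\gamma_t$ by replacing the subpath $\sigma$ of each earlier visit to $T_i$ by $d\theta\circ\sigma$. The endpoints of $\sigma$ lie over $\partial T_i\cup D$, so $(d\theta\circ\sigma)\sigma^{-1}$ is a horizontal loop. If these visits $\sigma_1,\dots,\sigma_m$ start at times $t_1<\dots<t_m$, then
$$(d\theta\circ\gamma_t)\,\gamma_t^{-1}=\prod_{q=1}^m\gamma_{t_q}\,(d\theta\circ\sigma_q)\,\sigma_q^{-1}\,\gamma_{t_q}^{-1}.$$
Each factor lies in $N$ by induction. Together with fact 1, this gives
$$\theta_*N_t=(d\theta\circ\gamma_t)^{-1}N\,(d\theta\circ\gamma_t)=N_t .$$
Since $\theta$ also preserves horizontality, it preserves $A$. By fact 2, $A$ is $\mathrm{Mod}(T_i)[\psi]$-invariant. Lemma 5(c) gives $A=\pi_1(T_i,y)$, which proves the claim.

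Since $\gamma$ was arbitrary, $N$ contains every conjugate of every horizontal loop in every $UT_i$. Lemma 10 finishes the proof. ∎

**Corollary 12.** An admissible curve $c$ that is dual to a curve in the orbit $\Gamma a$ lies in the orbit $\Gamma b$.

*Proof.* By Lemma 8 we may assume that $c$ is dual to $a$. We may also assume that $c$ agrees with $b$ near $a$. In $\Sigma'$ both curves become embedded arcs from $\partial\Sigma'$ to $\partial D$. Extend both by the same arc in $D$, ending at the centre with tangent $v_0$.

Each arc, together with $D$, can be retracted along itself into a collar of $\partial\Sigma'$. So there is an isotopy $\theta_t$ rel boundary with $\theta_1(b)=c$ and $\theta_1|_D=\mathrm{id}$. Put $\gamma(t)=d\theta_t(v_0)$. The tangent lifts of the arcs satisfy $\hat c\simeq\hat b\,\gamma$ rel endpoints.

Both closed curves are admissible, so $j\hat c\simeq j\hat b$ rel endpoints. Thus $\gamma\in\ker j_*$. By Proposition 11, $c=\mathrm{Push}(\gamma)(b)$ lies in $\Gamma b$. ∎

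## 6. Proof of Theorem 1

Call a block $S$ **rich** if it has a framing $\psi$ such that $\mathrm{Mod}(S)[\psi]\subset\Gamma$ and some nonseparating curve of $S$ with $\psi$-winding number 1 lies in $\Gamma a$. By Lemma 5(a), every such curve then lies in $\Gamma a$. The small block $W_*$ is rich by Lemma 7.

**Lemma 13.** If $S\subset S'$ are blocks, then $S$ is rich if and only if $S'$ is rich.

*Proof.* If $S'$ is rich, restrict its framing to $S$. By Lemma 5(a), $S$ contains a nonseparating curve of winding number 1. So $S$ is rich.

Conversely, let $(S,\psi)$ be rich. The ten curves of the surface $Y$ in (F2) form a basis of $H_1(Y)$, so $Y$ has a framing in which they all have winding number zero. By statement (i) in the proof of Lemma 5, this framed surface embeds in $(S,\psi)$. Choose a nonseparating curve $a'\subset Y$ with $\psi(a')=1$. Then $a'\in\Gamma a$.

The surface $S'\setminus Y$ is connected and $\partial S'\ne\emptyset$. So, up to isotopy, $S'$ is obtained from $Y$ by attaching disjoint bands. Close the core of the $i$-th band by an arc in $Y$ that crosses $a'$ once. Call the resulting curve $c_i$.

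Let $\zeta\in\pi_1Q$ be the central class of the fibre. Since $S'$ is a block, $j$ sends the tangent lift of $c_i$ to a power of $\zeta$. By Lemma 8, it sends the tangent lift of $a'$ to $\zeta^{\pm1}$, as it does for $a$. Twisting $c_i$ about $a'$ multiplies its class by $\zeta^{\pm1}$. So after applying a power of $\tau_{a'}$, we may assume that $c_i$ is admissible.

By Corollary 12, $c_i\in\Gamma b$, and hence $\tau_{c_i}\in\Gamma$. Extend $\psi|_Y$ over the bands to a framing $\psi'$ of $S'$ with $\psi'(c_i)=0$ for all $i$. The ten twists in $Y$ lie in $\Gamma$ because $S$ is rich. By (F2), $\mathrm{Mod}(S')[\psi']\subset\Gamma$. Since $\psi'(a')=1$, the block $S'$ is rich. ∎

Every accessible block is equivalent to $W_*$, and is therefore rich. Let $c$ be an admissible nonseparating curve in such a block. By Lemma 5(b), $c$ has a dual curve of $\psi$-winding number 1, and that curve lies in $\Gamma a$. By Corollary 12, $c\in\Gamma b$.

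Together with Proposition 9, this gives
$$\{\text{vanishing cycles}\}\subset\{\text{curves described in Theorem 1}\}\subset\Gamma b .$$
The first set is $\Gamma$-invariant, and it is nonempty because $\Gamma\neq1$. So the three sets are equal. ∎

## 7. The explicit forms

The next argument uses ideas of Dunfield–Thurston [DT] and Putman [P].

**Lemma 14.** Let $G$ be virtually polycyclic. There is $m(G)$ such that, for every $n\ge1$, every homomorphism $\pi_1\Sigma_{n\,m(G),1}\to G$ is trivial on some subsurface $\Sigma_{n,1}$.

*Proof.* It suffices to treat $n=1$, since $n$ disjoint one-holed tori can be joined by bands. The property then passes to extensions, with $m(G)=m(G/G_0)\,m(G_0)$. So we may assume that $G$ is $\mathbb Z$ or finite.

For $\mathbb Z$, take $m=2$. The homomorphism is a multiple of intersection with a nonseparating curve. The complement of that curve contains a one-holed torus.

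Let $|G|=q$. Take nonseparating curves $\alpha_1,\dots,\alpha_q$ in disjoint one-holed tori. Join them to a base point so that each product $\alpha_{i+1}\cdots\alpha_l$ is represented by a simple closed curve. Two of the $q+1$ initial products have the same image in $G$. So one product $\alpha_{i+1}\cdots\alpha_l$ is a nonseparating curve in the kernel.

In genus $q^2$ we therefore find $q$ disjoint dual pairs $(\alpha'_i,\beta_i)$ with every $\alpha_i'$ in the kernel. Repeat the argument for the $\beta_i$, using arcs that avoid the $\alpha_i'$. This gives a curve $\beta_{i+1}\cdots\beta_l$ in the kernel that is dual to $\alpha'_l$. A neighbourhood of these two curves is the required torus. ∎

### Proof of Theorem 2

Put $m=7\,m(\pi_1X)$, and let $k$ be so large that $\Sigma$ has genus at least $2m+1$. Every subsurface $\Sigma_{m,1}$ contains a block, by Lemma 14.

The graph of isotopy classes of these subsurfaces, with edges for disjointness, is connected. Indeed, $\mathrm{Mod}(\Sigma)$ is transitive on its vertices. Each Lickorish generator moves the first $m$ handles within the first $m+1$ handles, so both that vertex and its image are adjacent to the last $m$ handles.

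Disjoint blocks are equivalent. So all blocks lying in such subsurfaces are equivalent. Every block contains a copy of $\Sigma_{7,1}$, which is disjoint from some $\Sigma_{m,1}$. Hence all blocks are equivalent, and **every block is accessible**.

Let $c$ be a vanishing cycle. By Theorem 1 it is admissible and lies in a one-holed torus $H$ with trivial image in $\pi_1X$. By van Kampen's theorem, $\pi_1(\Sigma\setminus H)$ surjects onto $\pi_1X$. So does $\pi_1(\Sigma\setminus c)$.

Conversely, let $c$ be admissible with $\pi_1(\Sigma\setminus c)\to\pi_1X$ onto. Choose a dual curve $d$. Cut along $c$ and cap both boundary circles. The map to $X$ extends over the caps, since $c$ is null-homotopic in $X$.

Pushing one cap around a loop $\gamma$ in $\Sigma\setminus c$ replaces $d$ by another dual curve, and multiplies its class in $\pi_1X$ by the image of $\gamma$. By surjectivity, we can thus make $d$ null-homotopic in $X$.

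Let $H$ be a neighbourhood of $c\cup d$. Its complement contains a block. Joining that block to $H$ by a band gives a block in which $c$ is nonseparating. This block is accessible, so Theorem 1 applies. ∎

### Proof of Theorem 3

Lemma 8 gives $\Gamma\le\mathrm{Mod}(\Sigma)[\phi]$. By Theorem 2, $\Gamma$ contains the twist about every nonseparating curve of $\phi$-winding number zero. In genus at least 5 these twists generate $\mathrm{Mod}(\Sigma)[\phi]$, by Calderon–Salter [CS1]. For $r=1$ this is the Dehn–Lickorish theorem. ∎

### Proof of Corollary 4

The pencil of cubics on $\mathbb{CP}^2$ has full monodromy. Suppose that $\pi_1X=1$ and $b_2(X)\ge2$. Perturb and rescale $\omega$ so that $[\omega/2\pi]=m\,e_1$, where $e_1,e_2,\dots$ is a basis of $H^2(X;\mathbb Z)$. Choose $E$ with $c_1(E)=e_2-K$. Then
$$K+c_1(L_k)=km\,e_1+e_2$$
is primitive. Theorem 3 gives $\Gamma=\mathrm{Mod}(\Sigma)$ for large $k$.

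Conversely, suppose that a pencil on $X$ has full monodromy. The group $\pi_1X$ is the quotient of $\pi_1\Sigma$ by the vanishing cycles. In positive genus some vanishing cycle is nonseparating, since separating twists act trivially on homology. By fullness every nonseparating curve is then a vanishing cycle. So $\pi_1X=1$.

Suppose also that $b_2(X)=1$. Every component of a fibre meets the base locus, since otherwise it would have negative square. By Gompf's theorem [G], there is a symplectic form $\omega'$ for which the fibres are symplectic. Let $e$ generate $H^2(X;\mathbb Z)$, with the fibre dual to $de$ and $d>0$. The canonical class $K'$ of $\omega'$ has square $2\chi+3\sigma=9$, so $K'=\pm3e$.

If $K'=3e$, the fibre has genus at least 3. As in Lemma 8, the monodromy preserves winding numbers modulo $d+3$. Nonseparating curves take all winding numbers, so the monodromy is not transitive on them. This contradicts fullness.

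So $K'=-3e$ and $K'\cdot[\omega']<0$. By Liu's theorem [L], $X$ is rational or ruled. Since $b_2(X)=1$, it is diffeomorphic to $\mathbb{CP}^2$. ∎

## References

[A] D. Auroux, *Estimated transversality in symplectic geometry and projective maps*, arXiv:math/0010052.

[AMP] J. Amorós, V. Muñoz, F. Presas, *Generic behavior of asymptotically holomorphic Lefschetz pencils*, arXiv:math/0210325.

[B1] I. Banerjee, *A π₁ obstruction to having finite index monodromy and an unusual subgroup of infinite index in Mod(Σ_g)*, arXiv:2403.07280.

[B2] I. Banerjee, *Monodromy action on character varieties for Lefschetz pencils*, arXiv:2608.01700.

[BS1] I. Banerjee, N. Salter, *Monodromy and vanishing cycles for complete intersection curves*, arXiv:2408.06479.

[BS2] I. Banerjee, N. Salter, *Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces*, arXiv:2512.04018.

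[BSu] R. İ. Baykur, N. Sunukjian, *Exotic knottings and symmetries of surfaces in 4-manifolds*, arXiv:2607.27751.

[CL] R. Crétois, L. Lang, *The vanishing cycles of curves in toric surfaces I*, arXiv:1701.00608.

[CS1] A. Calderon, N. Salter, *Higher spin mapping class groups and strata of Abelian differentials over Teichmüller space*, Adv. Math. 389 (2021).

[CS2] A. Calderon, N. Salter, *Framed mapping class groups and the monodromy of strata of Abelian differentials*, arXiv:2002.02472.

[D1] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).

[D2] S. K. Donaldson, *Lefschetz pencils on symplectic manifolds*, J. Differential Geom. 53 (1999).

[D3] S. K. Donaldson, *Polynomials, vanishing cycles and Floer homology*, in Mathematics: Frontiers and Perspectives, AMS, 2000.

[DT] N. Dunfield, W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

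[F] L. Ferretti, *On positive braids, monodromy groups and framings*, arXiv:2111.08150.

[G] R. Gompf, *Toward a topological characterization of symplectic manifolds*, J. Symplectic Geom. 2 (2004).

[L] A.-K. Liu, *Some new applications of general wall crossing formula, Gompf's conjecture and its applications*, Math. Res. Lett. 3 (1996).

[M] J.-P. Mohsen, *Limit holomorphic sections and Donaldson's construction of symplectic submanifolds*, arXiv:1610.06111.

[P] A. Putman, *Partial Torelli groups and homological stability*, Algebr. Geom. Topol. 23 (2023).

[PS] P. Portilla Cuadrado, N. Salter, *Vanishing cycles, plane curve singularities and framed mapping class groups*, Geom. Topol. 25 (2021).

[RW] O. Randal-Williams, *Homology of the moduli spaces and mapping class groups of framed, r-Spin and Pin surfaces*, J. Topol. 7 (2014).

[S] N. Salter, *Monodromy and vanishing cycles in toric surfaces*, Invent. Math. 216 (2019).
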